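# Stability of syzygy points of canonical curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** In odd genus, we show that a power of the Chow form of a canonical curve without extra syzygies is a covariant of each nonzero space of its linear syzygies. This proves Fedorchuk's conjecture that the syzygy points of the balanced ribbon are semistable. It also shows that every smooth curve of odd genus and maximal gonality has stable syzygy points. In even genus, we prove that all syzygy points of a general curve, except possibly the last, are stable. The corresponding GIT quotients, proposed by Keel and Farkas, are therefore birational models of $M_g$.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a vector space of dimension $g\ge5$, and put $S=\operatorname{Sym}V$ and $m=g-2$. By a *canonical curve* we mean a subscheme $C\subset\operatorname{Proj}S$ whose coordinate ring $R=S/I$ is Gorenstein with Hilbert series
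$$(1+mz+mz^2+z^3)/(1-z)^2 .$$
Canonically embedded smooth curves and canonical ribbons are examples.

Write $K_{p,j}(C)=\operatorname{Tor}^S_p(R,\mathbb C)_{p+j}$. The linear syzygies form a subspace
$$K_p:=K_{p,1}(C)\ \subset\ A_p(V):=(\Lambda^pV\otimes V)/\Lambda^{p+1}V .$$
When $K_{p-1,2}(C)=0$, its dimension depends only on $g$ and $p$. The resulting point of a Grassmannian is called a *syzygy point*. Stability refers to the action of $\mathrm{SL}(V)$ on its Plücker vector.

Our $K_p$ is $\mathrm{Syz}_{p-1}$ in [DFS] and $\mathrm{Syz}_{(p-1,2)}$ in [F]. In particular $K_1=I_2$ is the second Hilbert point. By Voisin's theorems [V1, V2], the syzygy points of a general curve are defined for $1\le p\le\lfloor (g-1)/2\rfloor$. For odd $g$ the last one is the zero subspace, which is trivially semistable.

Keel and Farkas proposed using GIT quotients of syzygy points to reach the canonical model of $\overline M_g$ (see [DFS, F]). The first problem is to show that these quotients are nonempty. Fedorchuk made two conjectures.

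* **[F, Conjecture 5.1].** The syzygy points of a general canonical curve are semistable.
* **[F, Conjecture 5.2].** The syzygy points of the balanced canonical ribbon of genus $2k+1$ are semistable.

### Previous results

Alper–Fedorchuk–Smyth [AFS] proved semistability of $K_1$ for general curves and for the balanced ribbon. Fedorchuk–Jensen [FJ] proved it for Petri general curves, and left stability as an expectation. Deopurkar–Fedorchuk–Swinarski [DFS] proved semistability of $K_2$ for the balanced ribbon, and hence for general curves of odd genus. Fedorchuk [F] treated curves of genus six and K3 surfaces of odd genus. Apart from low genus cases, I know of no earlier result for canonical curves with $p\ge3$, or with $p=2$ and $g$ even.

### New results

**Theorem A.** Let $C$ be a canonical curve of genus $g=2k+1$ with irreducible support and $K_{k,1}(C)=0$. Let $1\le p\le k-1$. There is an $\mathrm{SL}(V)$-equivariant homogeneous polynomial map sending the Plücker vector of $K_p$ to a positive power of the Chow form of $C_{\rm red}$. In particular, if $C_{\rm red}$ is Chow semistable (resp. stable), then $K_p$ is semistable (resp. stable).

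**Corollary B.** Let $g=2k+1$ and $1\le p\le k-1$.

1. For every smooth curve of genus $g$ and maximal gonality $k+2$, the point $K_p$ is stable.
2. For every canonical ribbon with $K_{k,1}=0$, including the balanced ribbon, the point $K_p$ is semistable.

**Theorem C.** For a general curve of genus $g=2k\ge6$, the point $K_p$ is stable for $1\le p\le k-2$.

**Corollary D.** For every $g\ge5$ and $1\le p\le\lfloor(g-3)/2\rfloor$, the GIT quotient of the closure of the locus of syzygy points $K_p$ of smooth curves is birational to $M_g$.

This proves Conjecture 5.2 in full, and Conjecture 5.1 in every odd genus. In even genus it proves Conjecture 5.1 except for the single value $p=g/2-1$, **which is not settled here**.

### Method

Swinarski [Sw] proves semistability in Mukai's Grassmannians by mapping the Plücker vector, or a power of it, to a smaller representation and finding a nonzero invariant there. We apply this idea in all genera at once. In odd genus the smaller representation is the space of Chow forms, and the map is a determinant supplied by the theory of quiver semi-invariants.

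In even genus we combine the same determinant with a vanishing theorem of Aprodu–Voisin, Kempf's rationality theorem, and Franchetta's conjecture (a theorem). Coskun–Larson–Vogt [CLV] used Franchetta's conjecture in a similar spirit for normal bundles.

## 2. Preliminaries

### Weights

Let $\lambda$ be a one-parameter subgroup acting on a vector space. For $v\ne0$, let $w_\lambda(v)$ be the least weight in which $v$ has a nonzero component. Thus $\lim_{t\to0}\lambda(t)v$ exists exactly when $w_\lambda(v)\ge0$. For a subspace $K$, let $w_\lambda(K)$ be this number for its Plücker vector. It is the sum of the weights of the filtration induced on $K$ by the subspaces of weight $\ge a$.

By the Hilbert–Mumford criterion, $v$ is semistable if and only if $w_\lambda(v)\le0$ for all $\lambda$. It is stable if and only if $w_\lambda(v)<0$ for all nontrivial $\lambda$.

### Artinian reduction

Let $C$ be a canonical curve. Let $U\subset V$ be a *base point free pencil*, meaning a two-dimensional space of linear forms with no common zero on $C$. Put $P=V/U$, so that $\dim P=m$.

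A basis of $U$ is a regular sequence on $R$. Hence $\bar R=R/UR$ is Artinian Gorenstein with Hilbert function $(1,m,m,1)$, and the projection of Koszul complexes induces isomorphisms
$$\operatorname{Tor}^S_p(R,\mathbb C)\cong\operatorname{Tor}^{\operatorname{Sym}P}_p(\bar R,\mathbb C).$$

A choice of generator of $\bar R_3$ identifies $\bar R_2$ with $P^*$. The Koszul complex of $\bar R$ in degree $p+1$ becomes
$$\Lambda^{p+1}P\xrightarrow{\ \partial\ }\Lambda^pP\otimes P\xrightarrow{\ \partial\ }\Lambda^{p-1}P\otimes P^*\xrightarrow{\ \partial\ }\Lambda^{p-2}P .$$
The last map is contraction, and only the middle map depends on $C$. Put
$$A_p=A_p(P),\qquad B_p=\ker(\Lambda^{p-1}P\otimes P^*\to\Lambda^{p-2}P).$$
The middle map induces $\Psi_p:A_p\to B_p$. Its cokernel is $K_{p-1,2}(C)$, and the projection $A_p(V)\to A_p$ maps $K_p$ isomorphically onto $\bar K_p:=\ker\Psi_p$.

For $1\le p\le m$, Pieri's rule shows that $B_p$ is an irreducible representation of $\mathrm{GL}(P)$. We have
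$$\dim A_p=p\binom{g-1}{p+1},\qquad d_p:=\dim B_p=(g-1-p)\binom{g-1}{p-1}.$$
So when $\Psi_p$ is surjective,
$$n_p:=\dim K_p=\frac{g-1-2p}{p+1}\,d_p. \tag{1}$$

## 3. A determinant

Fix $1\le p<r\le m$. Contracting the exterior factor with an element of $P^*$ anticommutes with $\partial$. Therefore each $\theta\in\Lambda^{r-p}P^*$ induces maps $A_r\to A_p$ and $B_r\to B_p$. A $b\times a$ matrix $\Theta$ with entries in $\Lambda^{r-p}P^*$ induces maps
$$\Theta_A:A_r^{\oplus a}\to A_p^{\oplus b},\qquad \Theta_B:B_r^{\oplus a}\to B_p^{\oplus b}.$$
These do not depend on $C$, and they satisfy
$$\Psi_p^{\oplus b}\circ\Theta_A=(-1)^{r-p}\,\Theta_B\circ\Psi_r^{\oplus a}. \tag{2}$$

We use the following known fact. It is King's semistability criterion [Ki] for the Kronecker quiver, combined with the theorem that quiver semi-invariants are spanned by determinants [DW, SV].

> Let $\theta_1,\dots,\theta_n:E\to E'$ be linear maps between nonzero finite-dimensional vector spaces. Suppose that
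> $$\frac{\dim\sum_i\theta_i(X)}{\dim E'}\ge\frac{\dim X}{\dim E}$$
> for every subspace $X\subset E$. Then there are $a,b>0$ and $b\times a$ matrices $T_i$ such that $\sum_i\theta_i\otimes T_i:E^{\oplus a}\to E'^{\oplus b}$ is invertible.

**Lemma 1.** There exist $a,b>0$ and $\Theta$ such that $\Theta_B$ is invertible.

*Proof.* For a subspace $X\subset B_r$, let $\operatorname{Sh}X\subset B_p$ be the span of its contractions by $\Lambda^{r-p}P^*$. Put
$$f(X)=d_p\dim X-d_r\dim\operatorname{Sh}X .$$
By the fact above, it suffices to show that $f\le0$.

We have $\operatorname{Sh}(X+X')=\operatorname{Sh}X+\operatorname{Sh}X'$ and $\operatorname{Sh}(X\cap X')\subset\operatorname{Sh}X\cap\operatorname{Sh}X'$. Hence
$$f(X+X')+f(X\cap X')\ge f(X)+f(X').$$
It follows that a sum of maximizers of $f$ is a maximizer. The largest maximizer is therefore $\mathrm{GL}(P)$-invariant, so it is $0$ or $B_r$.

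For a basis $e_1,\dots,e_m$ of $P$, the element $e_1\wedge\dots\wedge e_{r-1}\otimes e_m^*$ of $B_r$ has a nonzero contraction. Thus $\operatorname{Sh}B_r=B_p$ by irreducibility, and $f(B_r)=f(0)=0$. ∎

Fix such $a$ and $b$. Then $ad_r=bd_p$. The polynomial $\Delta(\Theta)=\det\Theta_B$ is nonzero. It is $\mathrm{SL}(P)$-invariant, because $\mathrm{SL}(P)$ has no nontrivial characters.

Now suppose that $\Psi_r$ is surjective. By (2) and Lemma 1, **$\Psi_p$ is also surjective**. For $\kappa\in\Lambda^{n_p}A_p$ and $y\in\Lambda^{d_r}A_r$, define
$$\mathcal D(\kappa,y,\Theta)=\kappa^{\otimes b}\wedge\Theta_A(y^{\otimes a})\ \in\ \Lambda^{\rm top}(A_p^{\oplus b})\cong\mathbb C .$$
Here $\kappa^{\otimes b}$ is the wedge product of one copy of $\kappa$ from each summand, and similarly for $y^{\otimes a}$. The polynomial $\mathcal D$ has degree $b$ in $\kappa$ and degree $a$ in $y$. It is invariant under the simultaneous action of $\mathrm{SL}(P)$ on its three arguments.

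**Lemma 2.** Suppose that $\Psi_r$ is surjective. Let $\kappa$ be a Plücker vector of $\bar K_p$, and let $y$ be a Plücker vector of a complement $Y$ to $\bar K_r$ in $A_r$. Then
$$\mathcal D(\kappa,y,\Theta)=c\,\Delta(\Theta)$$
for a constant $c\ne0$ independent of $\Theta$.

*Proof.* Up to a nonzero constant, the left side is the determinant of the composite
$$Y^{\oplus a}\xrightarrow{\ \Theta_A\ }(A_p/\bar K_p)^{\oplus b}\xrightarrow[\ \sim\ ]{\ \Psi_p\ }B_p^{\oplus b}.$$
By (2), this composite is $\pm\Theta_B\circ(\Psi_r|_Y)^{\oplus a}$. The map $\Psi_r|_Y:Y\to B_r$ is an isomorphism independent of $\Theta$. ∎

**Lemma 3.** Suppose that $\Psi_r$ is surjective. For every one-parameter subgroup $\lambda$ of $\mathrm{SL}(P)$,
$$\frac{w_\lambda(\bar K_p)}{d_p}\le\frac{w_\lambda(\bar K_r)}{d_r}.$$

*Proof.* Choose an eigenbasis of $A_r$. The subspace $\bar K_r$ has a nonzero Plücker coordinate of weight $w_\lambda(\bar K_r)$. The basis vectors not occurring in this coordinate span a complement $Y$. Its Plücker vector $y$ is an eigenvector of weight $-w_\lambda(\bar K_r)$.

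Choose $\Theta$ with $\Delta(\Theta)\neq0$. By invariance and Lemma 2,
$$\mathcal D(\lambda(t)\kappa,\lambda(t)y,\Theta)=\mathcal D(\kappa,y,\lambda(t)^{-1}\Theta)=c\,\Delta(\Theta).$$
The right side is a nonzero constant. Every power of $t$ on the left has exponent at least $b\,w_\lambda(\bar K_p)-a\,w_\lambda(\bar K_r)$. This number is therefore at most $0$, and $a/b=d_p/d_r$. ∎

## 4. Odd genus

**Proof of Theorem A.** Let $g=2k+1$ and $r=k$. Then $\dim A_k=d_k$. Since $K_{k,1}(C)=0$, the map $\Psi_k$ is an isomorphism for *every* base point free pencil. So in Lemma 2 we can always take $Y=A_k$.

Fix an abstract vector space $P$ of dimension $m$, a generator $y$ of $\Lambda^{\rm top}A_k(P)$, and a matrix $\Theta$ with $\Delta(\Theta)\ne0$. For $\kappa\in\Lambda^{n_p}A_p(V)$, define a polynomial $\Phi(\kappa)$ on $\operatorname{Hom}(V,P)$ by
$$\Phi(\kappa)(\pi)=\mathcal D(\pi_*\kappa,\,y,\,\Theta).$$
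The map $\Phi$ is homogeneous of degree $b$. It is $\mathrm{SL}(V)$-equivariant, since $\Phi(\gamma\kappa)(\pi)=\Phi(\kappa)(\pi\gamma)$. The polynomial $\Phi(\kappa)$ is homogeneous of degree $b\,n_p(p+1)$ in $\pi$, and this degree is positive by (1).

Let $\mathrm{Ch}$ be the Chow form of $C_{\rm red}$. It defines the irreducible divisor in $\operatorname{Gr}(2,V)$ of pencils with a base point on $C$. Regard it as a polynomial on $\operatorname{Hom}(V,P)$ by using the maximal minors of $\pi$ as Plücker coordinates of $\ker\pi$.

This polynomial is irreducible. Indeed, the surjective maps form a $\mathrm{GL}(P)$-bundle over $\operatorname{Gr}(2,V)$, and the nonsurjective maps have codimension $3$. Moreover, $\mathrm{Ch}(\pi)\ne0$ exactly when $\pi$ is surjective and $\ker\pi$ is base point free.

Now let $\kappa$ be a Plücker vector of $K_p$. If $\mathrm{Ch}(\pi)\ne0$, then $\pi_*\kappa$ is a Plücker vector of $\bar K_p$ for the pencil $\ker\pi$. Lemma 2 gives $\Phi(\kappa)(\pi)\ne0$. Thus the nonconstant polynomial $\Phi(\kappa)$ vanishes only where the irreducible polynomial $\mathrm{Ch}$ does. By the Nullstellensatz,
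$$\Phi(\kappa)=c'\,\mathrm{Ch}^{\,e},\qquad c'\ne0,\quad e\ge1 .$$

For every one-parameter subgroup $\lambda$ of $\mathrm{SL}(V)$ it follows that
$$b\,w_\lambda(K_p)\le w_\lambda(\Phi(\kappa))=e\,w_\lambda(\mathrm{Ch}).$$
The Hilbert–Mumford criterion gives the last assertion. ∎

**Proof of Corollary B.** (1) A smooth curve of genus $2k+1$ and gonality $k+2$ has $K_{k,1}=0$, by Hirschowitz–Ramanan [HR] together with Voisin [V2].

The curve is not hyperelliptic. By Clifford's theorem, every proper subsystem of the canonical system of projective dimension $n\ge1$ has moving degree greater than $2n$. This says that the canonical embedding is linearly stable. Linearly stable curves are Chow stable [M, Theorem 4.12], so Theorem A applies.

(2) Canonical ribbons are arithmetically Gorenstein and are supported on a rational normal curve of degree $g-1$ [BE]. The Chow form of that curve is fixed by a copy of $\mathrm{SL}_2$ acting irreducibly on $V$. It is therefore semistable [Ke, Corollary 5.1], and Theorem A applies.

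The balanced ribbon has $K_{k-1,2}=0$ by Deopurkar's theorem [D]; see also [F, §5]. Since $\Psi_k$ is a map between spaces of equal dimension, this is equivalent to $K_{k,1}=0$. ∎

## 5. A syzygy point determines the curve

**Lemma 4.** Let $C$ be a canonical curve and let $1\le p<m$. Suppose that $K_{j,2}(C)=0$ for all $j\le p$. Then $I$ is generated by the contractions of $K_p$ with $\Lambda^{p-1}V^*$.

*Proof.* Let $F_\bullet$ be the minimal free resolution of $R$. By the hypothesis and Gorenstein duality, $F_j=K_j\otimes S(-j-1)$ for $1\le j\le p$. In particular $K_1=I_2$ generates $I$.

For $2\le j\le p$, the differential $K_j\to K_{j-1}\otimes V$ is, up to a nonzero scalar, adjoint to the contraction $V^*\otimes K_j\to K_{j-1}$. It suffices to show that this contraction is surjective.

If it is not, some minimal generator of $F_{j-1}^*$ maps to zero in $F_j^*$. Since $R$ is Cohen–Macaulay of codimension $m$, we have $\operatorname{Ext}_S^{j-1}(R,S)=0$. So that generator lies in the image of $F_{j-2}^*$, contradicting minimality. ∎

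## 6. Even genus

Let $g=2k\ge6$, and let $C$ be a smooth canonical curve with canonical bundle $\omega$. We assume:

$$K_{k,1}(C)=0,\quad\text{and}\quad K_{k,1}\bigl(C,\omega(x+y)\bigr)=0\ \text{ for general }x,y\in C. \tag{$*$}$$

The second group is the Koszul cohomology of the section ring of $\omega(x+y)$.

The first vanishing holds for a general curve by [V1]. Aprodu and Voisin construct a smooth curve of genus $2k$ with two distinct points satisfying the second [AV, proof of Theorem 3 in the arXiv version]. By semicontinuity and the irreducibility of $M_{g,2}$, condition $(*)$ holds for a general curve.

By duality, $K_{k-2,2}(C)\cong K_{k,1}(C)^*=0$. So $\Psi_{k-1}$ is surjective, and Section 3 applies with $r=k-1$. This time $\bar K_r\neq0$, and we bound its weight using a bilinear form.

Sections 2, 3, 5 and the next two propositions hold over any algebraically closed field of characteristic zero. We will apply them to the geometric generic curve.

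### 6.1. A nondegenerate form

Let $U=\langle s_1,s_2\rangle$ be any base point free pencil, and let $P=V/U$, of dimension $2k-2$. Let $\bar Z\subset\Lambda^{k-1}P\otimes P$ be the space of Koszul cycles. Under the $\mathrm{GL}(P)$-splitting $\Lambda^{k-1}P\otimes P=\Lambda^kP\oplus A_{k-1}$, we have $\bar Z=\Lambda^kP\oplus\bar K_{k-1}$. By (1),
$$\dim\bar Z=\binom{2k-2}{k}+\binom{2k-1}{k-2}=\frac{3\,d_{k-1}}{g-1}. \tag{3}$$

Trivialize $\Lambda^{2k-2}P$. Wedging the first factors and multiplying the second factors defines a product
$$\wedge:(\Lambda^{k-1}P\otimes P)\times(\Lambda^{k-1}P\otimes P)\to\operatorname{Sym}^2P .$$
It is symmetric or skew-symmetric according to the parity of $k-1$.

**Proposition 5.** Assume $(*)$. There is a linear functional $h$ on $\operatorname{Sym}^2P$ such that the form $h(\alpha\wedge\beta)$ is nondegenerate on $\bar Z$.

*Proof.* Choose $x,y$ general, and put
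$$D=x+y,\qquad L=\omega(D),\qquad W=H^0(\omega(-D)).$$
Then $V=U\oplus W$. Also $V':=H^0(L)=V\oplus\langle\varphi\rangle$, where $\varphi$ has a pole at both $x$ and $y$.

Let $M$ and $M'$ be the kernels of the evaluation maps $V\otimes\mathcal O\to\omega$ and $V'\otimes\mathcal O\to L$. They have ranks $2k-1$ and $2k$, and determinants $\omega^{-1}$ and $L^{-1}$. The snake lemma gives an exact sequence
$$0\to M\to M'\to\mathcal O(-D)\to0. \tag{4}$$

Put
$$G=\Lambda^{k-1}M\otimes\omega,\qquad Z=H^0(G),\qquad Z_D=H^0(G(-D)).$$
Then $Z$ is the space of Koszul cycles in $\Lambda^{k-1}V\otimes V$, and $Z_D=Z\cap(\Lambda^{k-1}V\otimes W)$. By Section 2, the projection $Z\to\bar Z$, written $\alpha\mapsto\bar\alpha$, is surjective.

*Step 1: a perfect pairing on the curve.* From (4) we obtain
$$0\to\Lambda^kM\otimes L\to\Lambda^kM'\otimes L\to G\to0 .$$
Since $(\Lambda^kM)^*\cong G$, Serre duality identifies the connecting map with a map
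$$\delta:Z\to H^1(\Lambda^kM\otimes L)=Z_D^* .$$
We claim that $\delta$ is surjective with kernel $\partial\Lambda^kV$.

The vanishing of $K_{k,1}(C,L)$ says that $H^0(\Lambda^kM'\otimes L)=\partial\Lambda^{k+1}V'$. Write
$$\Lambda^{k+1}V'=\Lambda^{k+1}V\oplus(\varphi\wedge\Lambda^kV).$$
The first summand maps to zero in $Z$, and $\partial(\varphi\wedge\eta)$ maps to $\pm\partial\eta$. Hence $\ker\delta=\partial\Lambda^kV$.

For surjectivity, it suffices to show that the surjection $H^1(\Lambda^kM'\otimes L)\to H^1(G)$ is an isomorphism. Its source is dual to $H^0(\Lambda^kM'\otimes L(-D))$. This space consists of the sections $\partial\eta$ with $\eta\in\Lambda^{k+1}V'$ killed by contraction with evaluation at $x$ and at $y$. Both evaluation functionals on $V'$ have kernel $V$, so the space is $\partial\Lambda^{k+1}V$.

The target is dual to $H^0(\Lambda^kM\otimes\omega)$, which contains $\partial\Lambda^{k+1}V$. So the target has dimension at least that of the source, and the claim follows.

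*Step 2: descent to $P$.* The kernel $M_U$ of $U\otimes\mathcal O\to\omega$ is identified with $\omega^{-1}$ by the section $\partial(s_1\wedge s_2)$. Repeating the construction of (4) with $U$ and $U'=U\oplus\langle\varphi\rangle$ gives an extension
$$0\to M_U\to M_{U'}\to\mathcal O(-D)\to0 .$$
Its pushout along $M_U\subset M$ is (4). Let
$$\varepsilon\in H^1(\omega^{-1}(D))=H^0(\omega^2(-D))^*$$
be its class.

The pushout along $M_U\subset U\otimes\mathcal O$ splits, because the projection $U'\to U$ extends this inclusion to $M_{U'}$. By Serre duality, $\varepsilon$ therefore vanishes on $s_1W+s_2W\subset H^0(\omega^2(-D))$.

Let $\mathrm{vol}$ be the generator of $\Lambda^{2k}V$ determined by $s_1\wedge s_2$ and our trivialization of $\Lambda^{2k-2}P$. For $\alpha\in Z$ and $\beta\in Z_D$, define $Q(\alpha,\beta)\in V\cdot W\subset\operatorname{Sym}^2V$ by
$$s_1\wedge s_2\wedge\alpha\wedge\beta=\mathrm{vol}\otimes Q(\alpha,\beta).$$
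The image of $Q(\alpha,\beta)$ in $\operatorname{Sym}^2P$ is $\bar\alpha\wedge\bar\beta$.

On $C$, the map $\partial$ is an antiderivation that kills $\alpha$ and $\beta$. Thus
$$\partial(s_1\wedge s_2)\wedge\alpha\wedge\beta=\partial(\mathrm{vol})\otimes Q(\alpha,\beta)|_C .$$
The section $\partial(\mathrm{vol})$ trivializes $\det M\otimes\omega$, and we use this trivialization in Step 1. The map $\delta$ is, up to sign, the wedge product with the class of (4), which is the image of $\varepsilon$. Hence, with a fixed sign,
$$\langle\delta\alpha,\beta\rangle=\pm\,\varepsilon\bigl(Q(\alpha,\beta)|_C\bigr).$$

The projection $V\cdot W\to\operatorname{Sym}^2P$ is surjective with kernel $U\cdot W$, and $\varepsilon$ kills the restriction of this kernel to $C$. So $\pm\varepsilon$ induces a functional $h$ on $\operatorname{Sym}^2P$ satisfying
$$\langle\delta\alpha,\beta\rangle=h(\bar\alpha\wedge\bar\beta)\qquad(\alpha\in Z,\ \beta\in Z_D). \tag{5}$$

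*Step 3: nondegeneracy.* Let $\alpha\in Z$ be such that $\bar\alpha$ lies in the radical of the form on $\bar Z$. By (5), $\delta\alpha=0$. By Step 1, $\bar\alpha\in\partial\Lambda^kP$.

Since $W\to P$ is an isomorphism, $\bar\alpha=\bar\beta$ for some $\beta\in\partial\Lambda^kW\subset Z_D$. By (5) and the (skew-)symmetry of the form, $\langle\delta\gamma,\beta\rangle=0$ for all $\gamma\in Z$. As $\delta$ is surjective, $\beta=0$. Hence $\bar\alpha=0$. ∎

### 6.2. The weight estimate

**Proposition 6.** Assume $(*)$, and let $1\le p\le k-2$. Let $\lambda$ be a nontrivial one-parameter subgroup of $\mathrm{SL}(V)$ with weights $\rho_1\ge\dots\ge\rho_g$. Suppose that the sum $V_{\ge\rho_2}$ of the weight spaces of weight at least $\rho_2$ has no base point on $C$. Then
$$w_\lambda(K_p)\le-\frac{(p+1)\,n_p}{2(g-1)}\,(\rho_1+\rho_2)<0 .$$

*Proof.* Put $u=\rho_1+\rho_2$. This is positive, since the weights sum to zero and are not all zero.

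Choose $s_1\ne0$ of weight $\rho_1$. Choose $s_2\in V_{\ge\rho_2}$ vanishing at none of the zeros of $s_1$ on $C$. After subtracting a multiple of $s_1$, we may assume that $s_2$ has weight $\rho_2$. Then $U=\langle s_1,s_2\rangle$ is a $\lambda$-invariant base point free pencil, and $\lambda$ acts on $P=V/U$ with weights $\rho_3,\dots,\rho_g$.

Replacing $\lambda$ by a power, we may assume that $g-2$ divides $u$. Adding $u/(g-2)$ to the weights on $P$ gives a one-parameter subgroup $\lambda'$ of $\mathrm{SL}(P)$. Since $\rho_3\le u/2$, its largest weight satisfies
$$0\le\tau:=\rho_3+\frac{u}{g-2}\le\frac{g\,u}{2(g-2)}. \tag{6}$$

Choose a basis $z_i$ of $\bar Z$ adapted to the weight filtration of $\lambda'$, so that $\sum_i w_{\lambda'}(z_i)=w_{\lambda'}(\bar Z)$. By Proposition 5, there is a permutation $\sigma$ with $z_i\wedge z_{\sigma(i)}\ne0$ for all $i$. All weights of $\operatorname{Sym}^2P$ are at most $2\tau$, so
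$$w_{\lambda'}(z_i)+w_{\lambda'}(z_{\sigma(i)})\le2\tau .$$
Sum over $i$. The summand $\Lambda^kP$ of $\bar Z$ has total weight zero, so (3) gives
$$w_{\lambda'}(\bar K_{k-1})=w_{\lambda'}(\bar Z)\le\tau\dim\bar Z=\frac{3\tau\,d_{k-1}}{g-1}.$$

Now apply Lemma 3 with $r=k-1$. Using (1) and $g-1-2p\ge3$, we get
$$w_{\lambda'}(\bar K_p)\le\frac{3\tau\,d_p}{g-1}=\frac{3\tau\,(p+1)\,n_p}{(g-1)(g-1-2p)}\le\frac{\tau\,(p+1)\,n_p}{g-1}.$$

The projection $V\to P$ is $\lambda$-equivariant, and it sends a Plücker vector of $K_p$ to a nonzero Plücker vector of $\bar K_p$. Therefore
$$w_\lambda(K_p)\le w_\lambda(\bar K_p)=w_{\lambda'}(\bar K_p)-\frac{(p+1)\,n_p\,u}{g-2}.$$
Combining these inequalities with (6) yields
$$\frac{w_\lambda(K_p)}{(p+1)\,n_p}\le\frac{g\,u}{2(g-1)(g-2)}-\frac{u}{g-2}=-\frac{u}{2(g-1)}.\qquad∎$$

### 6.3. Proof of Theorem C

Let $F=\mathbb C(M_g)$, and let $C$ be the generic curve over $F$. We use two known theorems.

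* **Franchetta's conjecture** (Harer; Arbarello–Cornalba [AC]; see also [Sch]). The Picard group of $C$ is generated by $\omega$. In particular, every divisor on $C$ defined over $F$ has degree divisible by $2g-2$.
* **Kempf's rationality theorem** [Ke, §4]. Let a connected reductive group over a perfect field $F$ act linearly, and let $v$ be an $F$-rational vector whose geometric orbit is not closed. Then there is a nontrivial one-parameter subgroup $\lambda$, defined over $F$, such that $\lim_{t\to0}\lambda(t)v$ exists.

Put $V=H^0(C,\omega)$, an $F$-vector space. The Plücker vector $\kappa$ of $K_p$ is defined over $F$, and $C_{\bar F}$ satisfies $(*)$.

Suppose that the $\mathrm{SL}(V)$-orbit of $\kappa$ is not closed. Kempf's theorem gives a nontrivial $\lambda$ defined over $F$ with $w_\lambda(K_p)\ge0$.

The subspace $V_{\ge\rho_2}$ is defined over $F$ and has dimension at least $2$. Its base divisor is therefore defined over $F$ and has degree less than $2g-2$. By Franchetta's conjecture, that divisor is zero. Proposition 6, applied over $\bar F$, now gives $w_\lambda(K_p)<0$, a contradiction. So the orbit of $\kappa$ is closed.

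The maps $\Psi_j$ are surjective for $j\le k-1$, so $K_{j,2}(C)=0$ for $j\le k-2$. By Lemma 4, the stabilizer of $\kappa$ preserves $C_{\bar F}$, and hence is finite. Thus $\kappa$ is stable. Stability is an open condition, so $K_p$ is stable for a general complex curve of genus $g$. ∎

## 7. Proof of Corollary D

Let $1\le p\le\lfloor(g-3)/2\rfloor$. By Corollary B and Theorem C, the point $K_p$ is stable for all curves in a dense open subset of $M_g$. This gives a dominant rational map from $M_g$ to the GIT quotient.

For a general curve, $\Psi_j$ is surjective for all $j\le p+1$, so Lemma 4 applies. Two general curves whose points $K_p$ lie in the same orbit are therefore projectively equivalent. The quotient separates stable orbits, so the map is generically injective. In characteristic zero it is then birational. ∎

## References

[AC] E. Arbarello, M. Cornalba, *The Picard groups of the moduli spaces of curves*, Topology 26 (1987).

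[AFS] J. Alper, M. Fedorchuk, D. Smyth, *Finite Hilbert stability of (bi)canonical curves*, Invent. Math. 191 (2013); arXiv:1109.4986.

[AV] M. Aprodu, C. Voisin, *Green–Lazarsfeld's conjecture for generic curves of large gonality*, C. R. Math. Acad. Sci. Paris 336 (2003); arXiv:math/0301261.

[BE] D. Bayer, D. Eisenbud, *Ribbons and their canonical embeddings*, Trans. Amer. Math. Soc. 347 (1995).

[CLV] I. Coskun, E. Larson, I. Vogt, *The normal bundle of a general canonical curve of genus at least 7 is semistable*, arXiv:2203.13211.

[D] A. Deopurkar, *Green's canonical syzygy conjecture for ribbons*, arXiv:1510.07755.

[DFS] A. Deopurkar, M. Fedorchuk, D. Swinarski, *Toward GIT stability of syzygies of canonical curves*, Algebr. Geom. 3 (2016); arXiv:1401.6101.

[DW] H. Derksen, J. Weyman, *Semi-invariants of quivers and saturation for Littlewood–Richardson coefficients*, J. Amer. Math. Soc. 13 (2000).

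[F] M. Fedorchuk, *Geometric invariant theory of syzygies, with applications to moduli spaces*, arXiv:1712.02776.

[FJ] M. Fedorchuk, D. Jensen, *Stability of 2nd Hilbert points of canonical curves*, Int. Math. Res. Not. 2013; arXiv:1111.5339.

[HR] A. Hirschowitz, S. Ramanan, *New evidence for Green's conjecture on syzygies of canonical curves*, Ann. Sci. École Norm. Sup. 31 (1998).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[M] D. Mumford, *Stability of projective varieties*, Enseign. Math. 23 (1977).

[Sch] S. Schröer, *The strong Franchetta conjecture in arbitrary characteristics*, arXiv:math/0203186.

[SV] A. Schofield, M. Van den Bergh, *Semi-invariants of quivers for arbitrary dimension vectors*, Indag. Math. 12 (2001).

[Sw] D. Swinarski, *Invariant polynomials and Mukai's models of moduli spaces of curves and K3 surfaces*, arXiv:2606.14339.

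[V1] C. Voisin, *Green's generic syzygy conjecture for curves of even genus lying on a K3 surface*, J. Eur. Math. Soc. 4 (2002).

[V2] C. Voisin, *Green's canonical syzygy conjecture for generic curves of odd genus*, Compos. Math. 141 (2005).
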